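\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}
\title{The Central Charge of Interacting Scalar Fields\\ in 1+1 Space-time Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
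\maketitle

\begin{abstract}
We show that the ground state energy of every $P(\phi)_2$ model on a circle of length $L$ equals $\varepsilon L-\pi c/(6L)+o(1/L)$, where $c=1-6/(m(m+1))$ for an integer $m\ge2$. At large distances the energy-momentum tensor generates two Virasoro algebras with this central charge. At the critical point of the $\phi^4_2$ model $c\ge1/2$. The proof rests on Nelson symmetry, as used by H\o egh-Krohn and by G\'erard and J\"akel.
\end{abstract}

\tableofcontents

\section{Introduction}

Conformal field theory predicts \cite{BCN,A} that the ground state energy of a relativistic model on a circle of length $L$ behaves as
\begin{equation}\label{casimir}
E_L=\varepsilon L-\frac{\pi c}{6L}+o(L^{-1}),
\end{equation}
where $c$ is the central charge of a Virasoro algebra which emerges at large distances. By the theorem of Friedan, Qiu and Shenker \cite{FQS}, the only values below $1$ compatible with unitarity are
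\begin{equation}\label{series}
c=1-\frac{6}{m(m+1)},\qquad m=2,3,\dots,
\end{equation}
that is $0,\frac12,\frac7{10},\frac45,\dots$ In 1986 Zamolodchikov \cite{Z2} proposed that the critical and multicritical points of one scalar field with polynomial interaction are described by this series. For the $P(\phi)_2$ models of constructive field theory, to our knowledge, neither (\ref{casimir}), nor (\ref{series}), nor any conformal symmetry has been established at a critical point.

The rigorous results on emergent conformal symmetry known to us use exact solvability or a small parameter. Giuliani and Mastropietro \cite{GM} proved the analog of (\ref{casimir}), with $c=1/2$, for weak perturbations of the planar Ising model. Conformal universality of bulk correlations under weak perturbations is the subject of \cite{O1}, and the six-vertex model is treated in \cite{DKLM}. On the axiomatic side, L\"uscher and Mack \cite{LM} derived the Virasoro relations from dilation invariance. The $c$-theorem \cite{Z1,P,CFL} explains why the trace of the energy-momentum tensor should vanish at large distances (see \cite{Ra} for recent operator-algebraic work on its entropic form). These arguments concern the vacuum on the line, and they do not determine $E_L$.

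We prove the following statements. The first two hold for every non-constant real polynomial $P$ which is bounded from below, with no restriction on its coefficients.
\begin{itemize}
\item[--] The expansion (\ref{casimir}) holds, and $c$ belongs to the series (\ref{series}) (Theorems \ref{mono} and \ref{main}).
\item[--] In an infinite volume vacuum obtained from periodic boundary conditions, all Wightman functions of the energy-momentum tensor have a large distance scaling limit. They converge to those of the conformal tensor with the same central charge $c$ (Theorem \ref{main}).
\item[--] At the critical point of the $\phi^4_2$ model, defined as the point where the uniform gap of the periodic Hamiltonians is lost, $m\ge3$ (Theorem \ref{critical}).
\end{itemize}
One expects $m=3$ in the last statement. We do not prove this, and we do not study the scaling limit of the field $\phi$ itself.

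We now sketch the argument. H\o egh-Krohn \cite{HK} and G\'erard and J\"akel \cite{GeJ} control the thermal model on the line by exchanging space and euclidean time, which turns it into the vacuum model on a circle. We use this {\em Nelson symmetry} mainly in the opposite direction. Convexity, H\"older's inequality and the Schwarz inequality for thermal traces become statements about the circle, and these are uniform in $P$.

The pressure at temperature $\beta^{-1}$ is $-E_\beta/\beta$, so the entropy density is $\pi c(\beta)/(3\beta)$ with
\begin{equation}\label{cL}
c(L):=\frac3\pi L^3\frac{d}{dL}\frac{E_L}{L}.
\end{equation}
Nelson symmetry in a moving frame shows that $c(L)$ decreases to a limit $c\in[0,1[$, which gives (\ref{casimir}). A second number $c_*$ is read off from the two-point function of the energy density on the line. Sum rules and Nelson symmetry give $c_*\ge c$.

The main difficulty is the converse inequality. We cut a long interval out of the line and glue it to its mirror image. This produces a reflection positive state of low energy on a circle, which agrees with the vacuum of the line on one half of the circle. In the scaling limit it generates a representation of two Virasoro algebras with mean central charge $c_*$. For central charge at most $1$, reflection positivity forces this representation to contain the weight zero. A vector of weight zero is a trial vector for $E_L$, and this yields $c_*\le c$.

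\subsection{Content of this paper}

Section \ref{s2} collects the facts about the model on the circle which we need, including the commutation relations of the energy density and two forms of Nelson symmetry.

Section \ref{s3} is devoted to the function $c(L)$. We derive {\em sum rules} in Subsection \ref{s31}, {\em monotonicity} in Subsection \ref{s32} and {\em energy bounds} in Subsection \ref{s33}. In Section \ref{s4} we compare circles of different lengths and construct the {\em doubled state}. The two-point function on the line is computed in Section \ref{s5}.

The {\em scaling limit} is taken in Section \ref{s6}, which contains the main theorem. Section \ref{s7} treats the {\em critical $\phi^4_2$ model}.

Appendix \ref{sA} contains the result on reflection positive lowest weight states, and Appendix \ref{sB} three auxiliary lemmas. Neither depends on the main text.

\section{The $P(\phi)_2$ model on the circle}\label{s2}

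In this section we fix the normalization of the model and recall its basic properties.

\subsection{Energy and momentum densities}

Let $S_L=\R/L\Z$. Let $\cH_L$ be the Fock space of the time-zero field $\phi$ and its conjugate momentum $\varpi$ on $S_L$, for an auxiliary mass $m_0>0$. The free Hamiltonian is $H^0$ and the number operator is $N$. A polynomial is called {\em admissible} if it is real, non-constant and bounded from below. The mass term is regarded as a part of $P$, so nothing depends on $m_0$.

Let $\delta_\epsilon$ be a smooth, compactly supported approximate identity, $\phi_\epsilon=\phi*\delta_\epsilon$ and $\varpi_\epsilon=\varpi*\delta_\epsilon$. We use the $L$-independent subtractions
\[
a_\epsilon=\frac1{4\pi}\int|k|\,|\hat\delta_\epsilon(k)|^2dk,\qquad
b_\epsilon=-\frac1{2\pi}\iint\delta_\epsilon(x)\delta_\epsilon(y)\log|x-y|\,dx\,dy,
\]
where $\hat\delta_\epsilon(0)=1$, and we set $\wick{Q(\phi_\epsilon)}=(e^{-b_\epsilon\partial^2/2}Q)(\phi_\epsilon)$. For smooth $f$ let
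\begin{equation}\label{dens}
\begin{aligned}
h(f)&=\lim_{\epsilon\to0}\int f\,\bigl(\tfrac12\varpi_\epsilon^2+\tfrac12(\phi_\epsilon')^2-a_\epsilon+\wick{P(\phi_\epsilon)}\bigr)\,dx,\\
j(f)&=-\lim_{\epsilon\to0}\int f\,\varpi_\epsilon\phi_\epsilon'\,dx,\qquad h_\pm=\tfrac12(h\pm j).
\end{aligned}
\end{equation}
The limits exist strongly on $\cD_1=\bigcap_n\cD(H^0N^n)$. The Hamiltonian $H_L$ and the momentum $J$ are the closures of $h(1)$ and $j(1)$. We write $H_L[Q]$ if $P$ is replaced by another polynomial $Q$, whose coefficients may depend on $x$.

Up to Wick reordering and an additive constant, $H_L$ is the Hamiltonian of \cite[Section 5.2]{GeJ}. The following facts are known.
\begin{itemize}
\item[--] $H_L$ is selfadjoint and $e^{-\beta H_L}$ is of trace class. The lowest eigenvalue $E_L$ is simple, and its eigenvector $\Omega_L$ is strictly positive in the Schr\"odinger representation \cite{HK,Si}, \cite[Proposition 5.4]{GeJ}. We set $\omega_L=(\Omega_L,\cdot\,\Omega_L)$ and $K=H_L-E_L$.
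\item[--] The spectrum condition $K\ge|J|$ holds \cite{HO}, \cite[Theorem 5.5]{GeJ}.
\item[--] $C^\infty(K):=\bigcap_n\cD(K^n)$ is continuously contained in $\cD_1$. These are the higher order estimates \cite{Ro}, \cite[Section 7]{DeG}, whose proof applies equally on the circle.
\end{itemize}
If $Q$ is real and $\deg Q\le\deg P$, then $P\pm\eta Q$ is admissible for small $\eta$. Hence $\int\wick{Q(\phi)}dx$ is form bounded by $H_L$, and analytic perturbation theory applies in the coefficients of $P$.

A dilation changes $b_\epsilon$ by a constant. Set
\begin{equation}\label{flow}
D=2+\frac1{4\pi}\partial^2,\qquad P_u=e^{uD}P .
\end{equation}
Then the fields $e^{2u}h_\pm(e^ux)$ for $P$ on $S_L$ are unitarily equivalent to the fields $h_\pm(x)$ for $P_u$ on $S_{e^{-u}L}$. In particular $E_L$ is analytic in $L$.

\subsection{Commutation relations and diffeomorphisms}

Let $L=2\pi$. We set $h_n=h(e^{-inx})$, and define $j_n$ and $h_{\pm,n}$ in the same way. Let $V_n(Q)=\int e^{-inx}\wick{Q(\phi)}dx$ and $\Theta_n=V_n(DP)$. Then
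\[
h_n=\ell_n+\bar\ell_{-n}-\tfrac1{12}\delta_{n,0}+V_n(P),\qquad j_n=\ell_n-\bar\ell_{-n},
\]
where $\ell_n,\bar\ell_n$ are the Virasoro generators of the massless free field, which have central charge $1$. The field $\wick{e^{\alpha\phi}}$ is primary, with both weights equal to $-\alpha^2/8\pi$. Therefore $[\ell_n+\bar\ell_{-n},V_m(Q)]$ depends only on $n+m$, and
\begin{equation}\label{comm}
\begin{aligned}
{[j_n,V_m(Q)]}&=(n-m)V_{n+m}(Q)-nV_{n+m}(DQ),\\
[h_n,h_m]&=(n-m)j_{n+m},\\
[j_n,h_m]&=(n-m)h_{n+m}+\tfrac16n^3\delta_{n+m,0}-n\Theta_{n+m}.
\end{aligned}
\end{equation}
Here $[A,B]$ stands for the form $(A^*\chi,B\xi)-(B^*\chi,A\xi)$. The identities hold first on Schwartz functions of the zero mode tensored with finite excitations of the other massless modes. They extend by continuity to $\cD_1$, and so hold on $C^\infty(K)$.

Now let $L$ be arbitrary and let $f>0$ be smooth. Then $y=\int_0^xdx'/f(x')$ maps $S_L$ onto $S_R$, where $R=\int dx/f$. The substitution $\phi(x)\mapsto\phi(y(x))$ is implemented by a unitary $U:\cH_L\to\cH_R$, and for real $v$
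\begin{equation}\label{diffeo}
U\bigl(h(f)+vj(f)\bigr)U^*=H_R[P_{\log f}]+vJ-\frac1{24\pi}\int\frac{f'^2}{f}\,dx
\end{equation}
on the smooth vectors of the massless free field. For the free part this is the transformation law with the Schwarzian derivative (see e.g.\ \cite{FH}). For the interaction it follows from $f\,dx=f^2dy$ and $|x-x'|\sim f\,|y-y'|$, as in (\ref{flow}).

\subsection{Nelson symmetry}

Let $Z(L,\beta)=\Tr e^{-\beta H_L}$ and $H^\vartheta_L[Q]=\cosh\vartheta\,H_L[Q]+\sinh\vartheta\,J$, defined as a form sum.

\begin{proposition}\label{nelson}
Divide $S_L$ into consecutive intervals of lengths $r_1,\dots,r_n$. Let $Q=Q_i$ on the $i$-th interval, where the $Q_i$ are admissible and of equal degree. Then for $\vartheta\in\R$
\[
\Tr_{\cH_L}e^{-\beta H_L^\vartheta[Q]}=\Tr_{\cH_\beta}\prod_{i=1}^ne^{-r_iH^\vartheta_\beta[Q_i]} .
\]
In particular $Z(L,\beta)=Z(\beta,L)$.
\end{proposition}

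\proof
Choose $m_0$ so small that each $Q_i-m_0^2\phi^2/2$ is bounded from below, and let $V$ be the corresponding interaction. Let first $\vartheta=i\alpha$ with $|\alpha|<\pi/2$. Let $\Gamma$ be the lattice spanned by two vectors of lengths $L$ and $\beta$ which form the angle $\pi/2-\alpha$.

By the Feynman-Kac-Nelson formula, each side equals a free trace times the expectation of $\exp(-\int\wick{Q(\phi)-m_0^2\phi^2/2})$ for the Gaussian measure of mass $m_0$ on $\R^2/\Gamma$. Here $Q$ is constant along the second period. The two expectations agree as in \cite[Lemma 5.3]{GeJ}, because our Wick ordering is invariant under rotations. By Poisson summation the logarithm of either free trace is
\[
|\R^2/\Gamma|\,\Bigl({\rm const}+\frac1{8\pi}\sum_{0\ne\gamma\in\Gamma}\int_0^\infty e^{-m_0^2s-|\gamma|^2/4s}\frac{ds}{s^2}\Bigr),
\]
with a constant depending only on $m_0$. The sign of $\vartheta$ on the right-hand side is immaterial by parity. This proves the identity for imaginary $\vartheta$.

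We have $|J|\le H^0$, and $\eta H^0+V$ is bounded from below for every $\eta>0$. So for $|{\rm Im}\,\vartheta|<\pi/2$ the generators form holomorphic families of sectorial forms, whose real parts dominate a positive multiple of $H^0$ up to a constant. Both traces are holomorphic in this strip, and the proposition follows.
\qed

For an open interval $I$, let $\cW(I)$ be the linear span of the Weyl operators $e^{i\phi(f)}e^{i\varpi(g)}$ with real $f,g\in C_0^\infty(I)$. It acts on $\cH_L$ whenever $L>|I|$. Let $\theta$ denote conjugation by the anti-unitary operator which combines $x\mapsto-x$ with complex conjugation in the Schr\"odinger representation. It preserves $H_L$ and maps $h_\pm(x)$ to $h_\pm(-x)$.

\begin{lemma}\label{schwarz}
Let $I=\,]0,l[$, $L>l$, $Y_i\in\cW(I)$, $t_i>0$ and $\beta=\sum t_i$. Then
\[
\Bigl|\Tr\prod_iY_ie^{-t_iH_L}\Bigr|^2\le Z(2L-2l,\beta)\;\Tr\prod_iY_i\theta(Y_i)e^{-t_iH_{2l}} .
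\]
In particular the last trace is non-negative.
\end{lemma}

\proof
Let first $Y_i=e^{i\phi(f_i)}e^{i\varpi(g_i)}$. Since $e^{i\varpi(g_i)}$ translates the field, the trace on the left is a path integral over fields on $S_L\times S_\beta$ which jump by $g_i$ at the time $s_i$ of the $i$-th insertion. Write such a field as $\phi+G$, where $G$ is real, supported in $I\times S_\beta$, piecewise linear in time, and has these jumps. By the Cameron-Martin formula, the trace is $Z(L,\beta)$ times the expectation of
\[
\cF=\exp\Bigl(i\sum_i(\phi+G)(s_i-0,f_i)-\int\bigl(\nabla\phi\cdot\nabla G+\tfrac12|\nabla G|^2+\wick{P(\phi+G)-P(\phi)}\bigr)\Bigr)
\]
for the interacting measure on the torus. Here $\nabla G$ is taken away from the jumps. For general $Y_i$ let $\cF$ be the corresponding linear combination.

The function $\cF$ depends only on the field in $I\times S_\beta$, and not on $L$. The function belonging to the $\theta(Y_i)$ is its reflected complex conjugate. Integrating $\cF$ over the fields in the strip with given boundary values, we obtain the kernel of an operator $\hat\cF$ on $\cH_\beta$. By the Markov property in the variable $x$, the two traces in the lemma are $\Tr\hat\cF e^{-(L-l)H_\beta}$ and $\Tr\hat\cF\hat\cF^*$. Since $Z(2L-2l,\beta)=\Tr e^{-2(L-l)H_\beta}$, the lemma is the Schwarz inequality for the trace.
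\qed

\section{The central charge in finite volume}\label{s3}

In this section we study the function (\ref{cL}). Let $L=2\pi e^u$, and let $\cE(u)=e^uE_L$ be the lowest eigenvalue of $H_{2\pi}[P_u]$. With a dot denoting $d/du=L\,d/dL$,
\[
c(L)=6(\dot\cE-2\cE).
\]

\subsection{Sum rules}\label{s31}

We work with $P_u$ on $S_{2\pi}$, with ground state $\Omega$ and expectation $\langle\,\cdot\,\rangle$. For $n\neq0$ define the measure
\[
\nu_n(dE)=12E\,\bigl(h_{-n}\Omega,1_{dE}(K)h_{-n}\Omega\bigr).
\]
It is supported in $[|n|,\infty[$, and $\nu_n=\nu_{-n}$ by parity.

\begin{proposition}\label{sumrule}
One has $c(L)<1$ and
\[
\int d\nu_n=n^4-c(L)n^2,\qquad \int\frac{d\nu_n}{E^2}\ge(n^2-1)\bigl(c(L)+\dot c(L)\bigr).
\]
\end{proposition}

\proof
In this proof $c$ stands for $c(L)$. From (\ref{comm}) we get
\begin{equation}\label{conserv}
Kh_{-n}\Omega=nj_{-n}\Omega,\qquad Kj_{-n}\Omega=n(h_{-n}-\Theta_{-n})\Omega ,
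\end{equation}
and therefore $(K^2-n^2)h_{-n}\Omega=-n^2\Theta_{-n}\Omega$. Since $\langle\Theta_0\rangle=\dot\cE$,
\begin{align*}
\int d\nu_n&=6n\langle[j_n,h_{-n}]\rangle=n^4-cn^2,\\
\int E^2d\nu_n&=6n^3\langle[j_n,h_{-n}-\Theta_{-n}]\rangle=n^4(n^2-c+\kappa),
\end{align*}
where $\kappa=6\langle V_0((D^2-2D)P_u)\rangle$. The case $n=1$ shows that $c\le1$. If $c=1$, then $\Theta_{-1}\Omega=0$. This is impossible, since $\Omega>0$ and $DP_u$ is not constant.

Let $\Pi_n=12(\Theta_{-n}\Omega,K^{-1}\Theta_{-n}\Omega)$ for $n\in\Z$, where $K^{-1}\Omega:=0$. For $n\ne0$
\[
\Pi_n=\frac1{n^4}\int\frac{(E^2-n^2)^2}{E^2}d\nu_n=\kappa-n^2+c+\int\frac{d\nu_n}{E^2}.
\]
Second order perturbation theory gives $\ddot\cE=\langle V_0(D^2P_u)\rangle-\Pi_0/6$, that is $\Pi_0=\kappa-\dot c$. Hence
\begin{equation}\label{pi}
\Pi_0-\Pi_n=n^2-c-\dot c-\int\frac{d\nu_n}{E^2}.
\end{equation}

On the torus $S_{2\pi}\times S_\beta$, let $g_\beta(x)$ be the covariance of $\int\wick{DP_u(\phi(t,x))}dt$ with the same variable at $x=0$. It is a continuous function of $x$. Let $\tilde\Theta$ be the centered variable, viewed as a selfadjoint operator on $\cH_\beta$. By Nelson symmetry
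\[
g_\beta(x)=\frac{\Tr\tilde\Theta e^{-xH_\beta[P_u]}\tilde\Theta e^{-(2\pi-x)H_\beta[P_u]}}{\Tr e^{-2\pi H_\beta[P_u]}}\ge0 .
\]
Expanding instead in the eigenvectors of $K$, we find
\[
\Pi_n=\lim_{\beta\to\infty}\frac{12\pi}{\beta}\int_0^{2\pi}g_\beta(x)\cos nx\,dx .
\]
As $1-\cos nx\le n^2(1-\cos x)$, it follows that
\[
\Pi_0-\Pi_n\le n^2(\Pi_0-\Pi_1)\le n^2(1-c-\dot c).
\]
Together with (\ref{pi}) this is the asserted inequality.
\qed

\subsection{Monotonicity}\label{s32}

Delacr\'etaz, Fitzpatrick, Katz and Walters \cite{DFKW} observed that the monotonicity of $c(L)$ expresses that sound is not faster than light. The proof below follows the principle, familiar from relativistic hydrodynamics \cite{HL}, that stability in every frame implies causality.

\begin{theorem}\label{mono}
{\rm (Existence of the central charge).} The function $c(L)$ is non-increasing, with limit $c\in[0,1[$. The limit $\varepsilon=\lim_{L\to\infty}E_L/L$ exists, and for all $L$
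\[
\frac{\pi c}{6L}\le\varepsilon L-E_L\le\frac{\pi c(L)}{6L}.
\]
In particular (\ref{casimir}) holds.
\end{theorem}

\proof
Let $\beta_0=\beta\cosh\vartheta$, $\beta_1=\beta\sinh\vartheta$ and $p(\beta^2)=-E_\beta/\beta$. By Proposition \ref{nelson} and the spectrum condition
\[
\lim_{L\to\infty}\frac1L\log\Tr e^{-\beta_0H_L-\beta_1J}=-\inf\sigma(H_\beta^\vartheta)=\beta_0\,p(\beta_0^2-\beta_1^2).
\]
By H\"older's inequality this function is convex on the cone $\beta_0>|\beta_1|$. On the line $\beta_0-\beta_1=s$ the variable $a=\beta_0^2-\beta_1^2$ is affine, and $2s\beta_0=a+s^2$. So $(a+s^2)p(a)$ is convex in $a$. Letting $s\to0$, we see that $LE_L$ is a concave function of $L^2$. This means that $\ddot\cE-2\dot\cE\le0$, or $\dot c\le0$.

Since $\beta^{-1}\log\Tr e^{-\beta H_L}$ decreases in $\beta$, so does $p$. Hence $c(L)\ge0$. The remaining claims follow by integrating (\ref{cL}) from $L$ to $\infty$.
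\qed

From now on we add a constant to $P$ so that $\varepsilon=0$. This normalization is preserved by $P\mapsto P_u$, and it gives
\begin{equation}\label{norm}
-\frac{\pi}{6L}\le E_L\le0 .
\end{equation}

\subsection{Energy bounds}\label{s33}

The next proof combines Flanagan's argument for the free field \cite{F} with the use of H\"older's inequality due to Guerra, Rosen and Simon (see \cite[Chapter VI]{Si}).

\begin{proposition}\label{qei}
For smooth $f>0$ one has, as forms on $C^\infty(K)$,
\[
2h_\pm(f)\ge-\frac\pi6\Bigl(\int\frac{dx}f\Bigr)^{-1}-\frac1{24\pi}\int\frac{f'^2}f\,dx .
\]
\end{proposition}

\proof
Consider Proposition \ref{nelson} on $S_R$ with $Q_i=P_{u_i}$. We apply H\"older's inequality for traces on $\cH_\beta$, and then Proposition \ref{nelson} to each factor:
\[
\Tr e^{-\beta H_R^\vartheta[Q]}\le\prod_i\bigl(\Tr e^{-RH_\beta^\vartheta[Q_i]}\bigr)^{r_i/R}=\prod_i\bigl(\Tr e^{-\beta H_R^\vartheta[Q_i]}\bigr)^{r_i/R}.
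\]
Let $\beta\to\infty$. The spectrum condition and (\ref{norm}) give $H_R[Q]+vJ\ge-\pi/(6R)$ for $v=\tanh\vartheta$. On a fixed vector this inequality extends to $v=\pm1$, and to $Q=P_{u(y)}$ with $u$ continuous. We conclude by (\ref{diffeo}) and density in $\cD_1$.
\qed

We record some consequences. In all of them the constants are independent of $P$ and of $L\ge2\pi$. Note that $2h_\pm(1)\le2K$. Taking $f=1+g$ with $g$ real and small in the Sobolev norm $\|\cdot\|_{H^1}$, and then using linearity, we get
\begin{equation}\label{formbound}
\|(K+1)^{-1/2}h_\pm(g)(K+1)^{-1/2}\|\le{\rm const}\,\|g\|_{H^1}.
\end{equation}
For $F\in C_0^\infty(\R\times S_L)$ let
\[
h_\pm(F)=\int e^{itK}h_\pm(F(t,\cdot))e^{-itK}dt .
\]
Since $[K,h_\pm(F)]=ih_\pm(\partial_tF)$, these operators preserve $C^\infty(K)$, and
\begin{equation}\label{opbound}
\|(K+1)^{p-1/2}h_\pm(F)(K+1)^{-p-1/2}\|\le{\rm const}_p\sum_{q\le p}\int\|\partial_t^qF(t,\cdot)\|_{H^1}dt
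\end{equation}
for all integers $p\ge0$.

Now let $L=2\pi$. From $[K,h_n]=-nj_n$ and (\ref{formbound}) we obtain
\begin{equation}\label{sharpbound}
\|(K+1)^{1/2}h_n(K+1)^{-3/2}\|\le{\rm const}_n .
\end{equation}
Finally take $f=1+a\cos(nx+\alpha)$ with $0<a<1$ and $n\ne0$, and extract the first Fourier coefficient in $\alpha$. This gives
\begin{equation}\label{modebound}
\|(2K+b)^{-1/2}h_{\pm,n}(2K+b)^{-1/2}\|\le\frac1a,\qquad b=\frac{1+n^2(1-\sqrt{1-a^2})}{12}.
\end{equation}

\section{Comparison of different circles}\label{s4}

\subsection{Locality}

Let $\cP$ be the free unital $*$-algebra generated by symbols $h_\pm(F)$, linear in $F\in C_0^\infty(\R^2)$, with $h_\pm(F)^*=h_\pm(\bar F)$. For an interval $I$ let $\cP(I)$ be the sub-algebra with test functions in the double cone $\{(t,x)\mid x\pm t\in I\}$. It acts on $C^\infty(K)\subset\cH_L$ whenever $L>|I|$. Note that $\theta(h_\pm(F))=h_\pm(\bar F(-\,\cdot\,))$. On $\cH_L\otimes\ell^2$ all operators act on the first factor.

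\begin{lemma}\label{local}
{\rm (i)} Let $W:\cH_{L'}\to\cH_L\otimes\ell^2$ be bounded, with $WY=YW$ for $Y\in\cW(I)$. Then $(A^*\chi,W\xi)=(\chi,WA\xi)$ for $A\in\cP(I)$ and all smooth vectors $\chi,\xi$ of the respective Hamiltonians.

{\rm (ii)} If $F$ is real and $h_\pm(F)\in\cP(I)$, then the closure of $h_\pm(F)$ is selfadjoint and affiliated to $\cW(I)''$. In particular the fields commute at space-like separation.
\end{lemma}

\proof
The operator $W_t=e^{-itH_L}We^{itH_{L'}}$ intertwines the Weyl operators of $I_t=\{x\mid x\pm t\in I\}$. This is the usual argument with Trotter's formula (see \cite[Theorem 6.4]{GeJ}). A free step shrinks the interval at unit speed. An interaction step does not shrink it, because the interaction inside the interval is intertwined, while the interaction outside commutes with the Weyl operators inside.

Hence $W_t$ intertwines the approximants in (\ref{dens}) for $f\in C_0^\infty(I_t)$ and small $\epsilon$. These are the same expressions on both circles. Letting $\epsilon\to0$ and integrating over $t$ proves (i) for $A=h_\pm(F)$. The general case follows by iteration.

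By (\ref{formbound}) and the commutator theorem \cite[Section X.5]{RS}, $h_\pm(F)$ is essentially selfadjoint on $C^\infty(K)$. Part (i), with $L'=L$ and $W\in\cW(I)'$, then gives (ii).
\qed

\subsection{Doubling an interval}

From now on $I=\,]0,\pi[$. The following construction is a continuum version of the reflection argument of Kennedy, Lieb and Shastry \cite{KLS}.

\begin{proposition}\label{double}
Let $L\ge2\pi$. There exist a unit vector $\psi\in\cH_{2\pi}\otimes\ell^2$ and a partial isometry $W:\cH_L\to\cH_{2\pi}\otimes\ell^2$ such that
\begin{itemize}
\item[\rm(i)] $W\Omega_L=\psi$ and $WY=YW$ for $Y\in\cW(I)$;
\item[\rm(ii)] $\|K^{1/2}\psi\|^2\le1/6$;
\item[\rm(iii)] for $Y_i\in\cP(I)$ and $t_i\ge0$ with $t_0,t_n>0$,
\begin{equation}\label{rp}
\bigl(\psi,e^{-t_0K}Y_1\theta(Y_1)e^{-t_1K}\cdots Y_n\theta(Y_n)e^{-t_nK}\psi\bigr)\ge0 .
\end{equation}
\end{itemize}
\end{proposition}

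\proof
Let $\mathcal S$ be the set of density matrices on $\cH_{2\pi}$ in which the products in (\ref{rp}) have non-negative expectation for all $Y_i\in\cW(I)$ and $t_i\ge0$. It is convex and closed in trace norm. By polarization $\Tr\varrho\,\theta(X)=\overline{\Tr\varrho X}$ for $\varrho\in\mathcal S$ and $X\in\cW(I)$.

Let $X=X^*\in\cW(I)$ and $H_X=H_{2\pi}+X+\theta(X)$. We apply Lemma \ref{schwarz} with $n$ factors $Y_i=1-\beta X/n$ and $t_i=\beta/n$, and let $n\to\infty$. This gives
\[
\bigl(\Tr e^{-\beta(H_L+X)}\bigr)^2\le Z(2L-2\pi,\beta)\,\Tr e^{-\beta H_X}.
\]
The same approximation, with further factors inserted, shows that the Gibbs states of $H_X$ belong to $\mathcal S$. Letting $\beta\to\infty$ we find a ground state of $H_X$ in $\mathcal S$, and
\[
\inf\sigma(H_X)\le2\bigl(E_L+\omega_L(X)\bigr)-E_{2L-2\pi}\le2\omega_L(X)+\tfrac1{12}.
\]
Set
\[
\Phi(\varrho,X)=\Tr\varrho K+2\bigl(\Tr\varrho X-\omega_L(X)\bigr).
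\]
Since $K\le H_{2\pi}+\frac1{12}$, we have shown that $\sup_X\min_{\varrho\in\mathcal S}\Phi\le1/6$. The function $\Phi$ is affine in each variable. Its sublevel sets in $\varrho$ are compact, because $K$ has compact resolvent. By the minimax theorem for inf-compact functions \cite[Section 6.2]{AE}, there is one $\varrho\in\mathcal S$ with $\Phi(\varrho,X)\le1/6$ for all $X$. As $X$ ranges over a real vector space, $\varrho$ coincides with $\omega_L$ on $\cW(I)$, and $\Tr\varrho K\le1/6$.

Let $\psi$ be a purification of $\varrho$. Define $WY\Omega_L=Y\psi$ for $Y\in\cW(I)$, and $W=0$ on the orthogonal complement of these vectors. This proves (i) and (ii).

By Kaplansky's theorem (\ref{rp}) holds for $Y_i\in\cW(I)''$. Let now $Y_i\in\cP(I)$, written as sums of monomials of equal length in real fields, with factors $1$ inserted where necessary. We replace each field by a spectral truncation, with one cutoff for each position in the monomials. By Lemma \ref{local} (ii) the truncated $Y_i$ lie in $\cW(I)''$. Removing the cutoffs one at a time, starting from the right, we always act on a smooth vector. This yields (iii).
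\qed

\section{The thermodynamic limit}\label{s5}

Since $c(L)$ is monotone and bounded, there is a sequence $L_k\to\infty$ with $\dot c(L_k)\to0$. By (\ref{opbound}) we may pass to a subsequence such that
\[
\omega(A)=\lim_{k\to\infty}\omega_{L_k}(A)
\]
exists for all $A\in\cP$. We fix any sequence with these two properties.

Let $\delta_s$ be the automorphism of $\cP$ which replaces $h_\pm(t,x)$ by $s^2h_\pm(st,sx)$, and let $\omega^s=\omega\circ\delta_s$. This is the limit of the ground states for $P_{\log s}$ on the circles of length $L_k/s$. So (\ref{opbound}) shows that the Wightman functions of $\omega^s$ are tempered, uniformly in $s$. They are translation invariant, and the one-point functions vanish by (\ref{norm}). We write $\hat F(E,k)=\int F(t,x)e^{iEt-ikx}dt\,dx$.

\begin{proposition}\label{twopoint}
There is a number $c_*\ge c$ such that for all $F$
\[
\lim_{s\to\infty}\omega^s\bigl(h_\pm(F)^*h_\pm(F)\bigr)=\frac{c_*}{48\pi^2}\int_0^\infty k^3|\hat F(k,\pm k)|^2dk .
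\]
\end{proposition}

\proof
For $k=2\pi n/L\ne0$, let $\nu_{L,k}$ be $(2\pi/L)^4$ times the image of $\nu_n$ under $E\mapsto2\pi E/L$. Its total mass is at most $k^4$. Let $\nu^L=\frac{2\pi}L\sum_k\delta_k\otimes\nu_{L,k}$. By (\ref{conserv}) the truncated two-point function of $\omega_L$ is
\begin{equation}\label{spectral}
\frac1{48\pi^2}\int|\hat F(E,k)|^2\,\frac{(k\pm E)^2}{4k^2E}\,d\nu^L(k,E).
\end{equation}
Along a subsequence of $\{L_k\}$ the measures $\nu^L$ converge vaguely to a measure $dk\,\nu_k(dE)$. Here $\nu_k=\nu_{-k}$ has mass at most $k^4$ and support in $[|k|,\infty[$. The fraction in (\ref{spectral}) is at most $E/k^2$, so the integrals converge as well.

The distribution $\int e^{ikx}\cos(Et)\,\nu_k(dE)\,dk$ is a multiple of $\partial_t\,\omega([h(t,x),h(0,0)])$. It vanishes for $|x|>|t|$ by Lemma \ref{local}. By Lemma \ref{KL} there is a finite measure $\rho$ on $[0,\infty[$ such that
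\[
\nu_k=k^4\int\delta_{\sqrt{k^2+\mu^2}}\;\rho(d\mu).
\]
The inequality in Proposition \ref{sumrule} passes to the limit, since $E^{-2}$ vanishes at infinity. It becomes
\[
\int\frac{k^2}{k^2+\mu^2}\,\rho(d\mu)\ge c,\qquad k\ne0 .
\]
Letting $k\to0$ we find $c_*:=\rho(\{0\})\ge c$. The passage from $\omega$ to $\omega^s$ replaces $\mu$ by $s\mu$, and the proposition follows by dominated convergence.
\qed

\section{The scaling limit}\label{s6}

In this section we take the limit of the doubled states and show that it carries a representation of two Virasoro algebras. The use of the Fourier modes of the energy density as approximate Virasoro generators goes back to Koo and Saleur \cite{KS}.

\subsection{The limiting Hilbert space}

Fix an ultrafilter on $[1,\infty[$ converging to $\infty$, and a free ultrafilter on the positive integers. For families indexed by $\iota=(r,k)$ we write $\Lim=\lim_r\lim_k$ for the iterated limit along these ultrafilters.

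Fix also $M\ge1$. Only $M=1$ will be needed, except in one step. We apply Proposition \ref{double} to the polynomial $P_{\log(Mr)}$ and the length $L_k/(Mr)$, for large $k$. We obtain vectors $\psi_\iota$ and operators $K_\iota$ on $\cH_{2\pi}\otimes\ell^2$. By Theorem \ref{mono}
\begin{equation}\label{limenergy}
\Lim\,\inf\sigma\bigl(H_{2\pi}[P_{\log(Mr)}]\bigr)=-c/12 .
\end{equation}

Let $\cD$ be the space of families $\chi=(\chi_\iota)$ with $\Lim\|K_\iota^p\chi_\iota\|<\infty$ for all $p\ge0$, modulo null vectors of the scalar product $\Lim(\chi_\iota,\xi_\iota)$. Let $\cH$ be its completion. The translations induce a strongly continuous unitary group on $\cH$. Its generators are again called $K$ and $J$, and $K\ge|J|$. Continuous functions of $K$ vanishing at infinity act componentwise, so $\cD$ contains all vectors of bounded energy.

By (\ref{opbound}) the operators $h_\pm(F)$ act on $\cD$, and they are local and covariant. By (\ref{formbound}) the $h_{\pm,n}$ define forms on $\cD$, which satisfy (\ref{modebound}). A family with bounded energy expectation defines a vector in $\cH$, because it is uniformly approximated by its images under $e^{-tK_\iota}$. This has two consequences. First, by (\ref{sharpbound}), $h_n$ maps $\cD$ into $\cH$, and the relation
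\begin{equation}\label{DS}
[h_n,h_m]=(n-m)j_{n+m}
\end{equation}
holds in the limit. Second, $(\psi_\iota)$ defines a unit vector $\psi\in\cH$, which satisfies (ii) and (iii) of Proposition \ref{double}.

Let $A\in\cP(I)$, $\chi\in\cD$ and $|A|_M^2=\lim_r\omega^{Mr}(A^*A)$. Lemma \ref{local} (i) gives
\begin{equation}\label{transfer}
|(A^*\chi,\psi)|\le\|\chi\|\,|A|_M,\qquad
\bigl|\lim_r\omega^{Mr}(A)-(A^*\chi,\psi)\bigr|\le\|\psi-\chi\|\,|A|_M .
\end{equation}

Set $d_\pm(F)=h_\pm(\partial_tF\pm\partial_xF)$. Let $\cN\subset\cH$ be the orthogonal complement of all vectors $d_\pm(F)\chi$ with $\chi\in\cD$. It is closed and translation invariant. Let $\cN_0$ be the space of its vectors of bounded energy.

\begin{lemma}\label{null}
One has $\psi\in\cN$, and $\cN\cap\cD$ is invariant under all $h_\pm(G)$.
\end{lemma}

\proof
Suppose that $\xi\in\cH$ is orthogonal to $d_\pm(F)\cD$ for all $F$ supported in some non-empty open set. Let $U(a)$ denote the translations. For such $F$ and $\chi\in\cD$, the function $(U(a)d_\pm(F)\chi,\xi)$ vanishes for small $a$. By the spectrum condition it vanishes for all $a$. A partition of unity shows that $\xi\in\cN$.

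This applies to $\xi=\psi$, by (\ref{transfer}) and Proposition \ref{twopoint}. By locality it also applies to $\xi=h_\pm(G)\eta$, if $\eta\in\cN\cap\cD$ and $G$ has small support. Every $G$ is a finite sum of such functions.
\qed

\subsection{The Virasoro relations}

\begin{proposition}\label{vir}
The operators $L_n=h_{+,n}$ and $\bar L_n=h_{-,-n}$, $n\ne0$, preserve $\cN_0$. Together with $L_0=\frac12[L_1,L_{-1}]$ and $\bar L_0=\frac12[\bar L_1,\bar L_{-1}]$, they generate two commuting Virasoro algebras with a common central element $C$, and $0\le C\le1$. Moreover $J=L_0-\bar L_0$ and
\begin{equation}\label{Klim}
K=L_0+\bar L_0+\frac{c-C}{12}+4\pi\Lambda ,
\end{equation}
where $\Lambda$ is central. On the subspace $\{K\le E\}$ of $\cN$, the operators $L_0$, $\bar L_0$ and $\Lambda$ are bounded by a constant depending only on $E$.
\end{proposition}

\proof
Let $\chi\in\cD$ and $\xi\in\cN_0$. The condition $d_\pm(F)\xi=0$ says that
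\[
(\chi,e^{itK}h_{\pm,n}e^{-itK}\xi)=e^{\mp int}(\chi,h_{\pm,n}\xi).
\]
So on $\cN_0$ each $h_{\pm,n}$ equals a smeared field $h_\pm(G)$, and it shifts the energy by $\mp n$. By Lemma \ref{null} it preserves $\cN_0$.

Let $n,m\ne0$. We insert $h_n=L_n+\bar L_{-n}$ into (\ref{DS}) and conjugate by $e^{itK}$. The four commutators on the left have the frequencies $\pm(n+m)$ and $\pm(n-m)$. For $n\ne\pm m$ these are distinct, and we get
\[
[L_n,L_m]=(n-m)L_{n+m},\qquad[\bar L_n,\bar L_m]=(n-m)\bar L_{n+m},\qquad[L_n,\bar L_m]=0 .
\]
The last relation extends to $n=\pm m$, because $L_n$ is a multiple of $[L_{3n},L_{-2n}]$. For $m=-n$ the frequency zero gives
\[
[L_n,L_{-n}]-[\bar L_n,\bar L_{-n}]=2nJ .
\]
Hence $[L_n,L_{-n}]$ commutes with all $\bar L_k$, and its commutator with $L_k$ is $2n[J,L_k]=-2nkL_k$. Thus $[L_n,L_{-n}]-2nL_0$ is central, and it coincides with the corresponding barred operator. By the Jacobi identity it has the form $\frac1{12}(n^3-n)C$. The operator $K-L_0-\bar L_0$ is central as well, and this defines $\Lambda$. The last assertion follows from (\ref{modebound}).

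Let $\xi\in\cN_0$ be a unit vector of energy at most $E$, and let $n>E$. Then $L_n\xi=0$, and (\ref{modebound}) gives
\[
0\le2n(\xi,L_0\xi)+\frac{n^3-n}{12}(\xi,C\xi)=\|L_{-n}\xi\|^2\le\frac{(2E+b)(2E+2n+b)}{a^2}.
\]
For $a=n^{-3/4}$ the right-hand side is $\frac1{12}n^3(1+o(1))$. Hence $0\le C\le1$.
\qed

Let $T(y)=\frac1{2\pi}\bigl(\sum_nL_ne^{iny}-\frac{C}{24}\bigr)$, and define $\bar T(y)$ in the same way from $\bar L_ne^{-iny}$. By (\ref{limenergy}) we have $h_0=K-c/12$. So on $\cN\cap\cD$
\begin{equation}\label{chiral}
\begin{gathered}
h_+(t,x)=T(x-t)+\Lambda,\qquad h_-(t,x)=\bar T(x+t)+\Lambda,\\
i[T(f),T(g)]=T(fg'-f'g)+\frac{C}{24\pi}\int f'''g\,dy .
\end{gathered}
\end{equation}

\subsection{Identification of the central elements}

The point of the next lemma is that $C$ and $\Lambda$ can be measured inside $I$. Fix a real $g_0\in C_0^\infty(I)$ with integral $1$. For $f\in C_0^\infty(I)$ let $\tau(f)=h_+(F)\in\cP(I)$, where $F(t,x)=2f(x-t)g_0(x+t)$. It acts on $\cN\cap\cD$ as $T(f)+\Lambda\int f$. For real $f$ it follows from (\ref{chiral}) that
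\[
B(f):=i[\tau(f),\tau(f')]-\tau(ff''-f'^2)\quad\hbox{acts as}\quad2\Lambda\|f'\|_2^2-\frac{C}{24\pi}\|f''\|_2^2 .
\]
The same computation shows that $\theta(B(f))$ acts as the same operator. Using two functions with different ratios $\|f''\|_2/\|f'\|_2$, we obtain real linear combinations $A_C,A_\Lambda\in\cP(I)$ which act as $C$ and $\Lambda$.

\begin{lemma}\label{central}
For $M=1$ one has $\Lambda\psi=0$ and $(\psi,C\psi)=c_*$.
\end{lemma}

\proof
Let $\psi_E=1_{[0,E]}(K)\psi$. Then $\|\psi-\psi_E\|^2\le1/(6E)$ for every $M$. Proposition \ref{twopoint} gives $\lim_s\omega^s(B(f))=-\frac{c_*}{24\pi}\|f''\|_2^2$, and hence $\lim_s\omega^s(A_C)=c_*$. The second claim follows from (\ref{transfer}) with $\chi=\psi_E$ and $E\to\infty$.

For the first claim we let $M$ vary. The element $A=\delta_{1/M}(A_\Lambda^*A_\Lambda)$ belongs to $\cP(I)$. The relations (\ref{chiral}) keep their form under $\delta_{1/M}$, with the same $C$ and with $\Lambda$ replaced by $M^{-2}\Lambda$. So $A$ acts as $M^{-4}\Lambda^2$. On the other hand $\omega^{Mr}\circ\delta_{1/M}=\omega^r$. We use (\ref{transfer}) in the space constructed with the parameter $M$, taking $\chi=\psi_E$, and get
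\[
|A_\Lambda|_1^2\le{\rm const}_E\,M^{-4}+(6E)^{-1/2}\,|A_\Lambda^*A_\Lambda|_1 .
\]
Letting first $M$ and then $E$ tend to infinity, we find $|A_\Lambda|_1=0$. For $M=1$ the first inequality in (\ref{transfer}) now gives $(\Lambda\chi,\psi)=0$ for all $\chi\in\cN_0$.
\qed

From now on $M=1$. The notation $\omega_{\gamma,\Delta}$ for lowest weight functionals is explained in Appendix \ref{sA}.

\begin{lemma}\label{Cc}
One has $C\psi=c\psi$ and $c_*=c$. The functional $\omega_{c,0}$ is unitary.
\end{lemma}

\proof
Let $\mathcal C\subset\cN\cap\cD$ be the set of vectors
\[
e^{-t_0K}Y_1\theta(Y_1)e^{-t_1K}\cdots Y_n\theta(Y_n)e^{-t_nK}\psi,\qquad Y_i\in\cP(I),\ t_i\ge0,\ t_n>0,
\]
and let $\cM$ be its closed span. The space $\cM$ contains $\psi$ and reduces $K$. By Lemma \ref{central}, $\Lambda$ vanishes on it. By polarization the span of $\mathcal C$ is invariant under $\cP(I)$. If $\xi\in\cM$ and $\eta\perp\cM$ have bounded energy, then $(\eta,T(y)\xi)$ and $(\eta,\bar T(y)\xi)$ are trigonometric polynomials which vanish on $I$. They vanish identically. So $\cM\cap\cN_0$ is invariant under all $L_n$ and $\bar L_n$.

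Let $a\in[0,1]$ be such that the projection $e=1_{[a,1]}(C)$ does not annihilate $\psi$. By (\ref{rp}), every $\xi\in\mathcal C$ satisfies
\begin{equation}\label{rp2}
(\xi,Y\theta(Y)\xi)\ge0,\qquad Y\in\cP(I).
\end{equation}
We may replace $Y$ by $p(A_C)Y$, with real polynomials $p$ such that $p(C)\to e$ strongly. Hence (\ref{rp2}) holds also for $\xi\in e\,\mathcal C$.

Let $k_0\ge0$ be the infimum of the spectrum of $K$ on $e\cM$. For each $\eta>0$, some $\xi\in e\,\mathcal C$ has a non-zero component of energy below $k_0+\eta$. The normalized vectors $e^{-tK}\xi$ satisfy (\ref{rp2}). As $t\to\infty$, their components of energy above $k_0+\eta$ tend to zero, together with all energy moments. For $\eta<1$ the remaining components lie in a subspace annihilated by all $L_n$ and $\bar L_n$ with $n>0$. On this subspace, expectations of polynomials in $T$ are computed by normal ordering, as integrals of lowest weight functionals over the spectrum of $(C,L_0)$.

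We let $t\to\infty$ and then $\eta\to0$, along subsequences. The joint spectral measures of $(C,L_0,\bar L_0)$ converge to a probability measure $\mu(d\gamma,d\Delta,d\bar\Delta)$ of compact support. By (\ref{Klim}), on this support
\[
a\le\gamma\le1,\qquad\Delta+\bar\Delta+\frac{c-\gamma}{12}=k_0 .
\]
The functionals $\omega_{\gamma,\Delta}$ and $\omega_{\gamma,\bar\Delta}$ are unitary there, as one sees by applying polynomials in $C,L_0,\bar L_0$ to our vectors. By (\ref{rp2}) and (\ref{opbound}), the mixtures $\int\omega_{\gamma,\Delta}\,d\mu$ and $\int\omega_{\gamma,\bar\Delta}\,d\mu$ are reflection positive. Proposition \ref{weight} gives $\Delta=\bar\Delta=0$ on the support of $\mu$. Since $k_0\ge0$, we conclude that
\[
a\le\gamma\le c .
\]

Thus the spectral measure of $C$ in $\psi$ is supported in $[0,c]$. Its mean is $c_*\ge c$, so it is concentrated at $c$. Taking $a=c$ above, we find that $\omega_{c,0}$ is unitary.
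\qed

\subsection{The main theorem}

\begin{theorem}\label{main}
{\rm (Quantization of the central charge).} Let $P$ be admissible, and let $c$ be the constant in (\ref{casimir}).
\begin{itemize}
\item[\rm(i)] $c=1-6/(m(m+1))$ for an integer $m\ge2$.
\item[\rm(ii)] For the vacuum $\omega$ of Section \ref{s5}, the limit $\lim_{s\to\infty}\omega^s(A)$ exists for all $A\in\cP$. It is the vacuum functional of two commuting Virasoro fields on the line, $h_+=T(x-t)$ and $h_-=\bar T(x+t)$, each with central charge $c$.
\end{itemize}
\end{theorem}

\proof
Since $0\le c<1$ and $\omega_{c,0}$ is unitary, (i) follows from \cite{FQS}.

Let $\omega^\infty=\lim_r\omega^r$. By (\ref{transfer}) it annihilates every element of $\cP(I)$ which acts as zero on $\cM\cap\cN_0$. Hence, for test functions in the double cone over $I$, it annihilates the ideal generated by the following relations: $d_\pm(F)=0$, $[h_+,h_-]=0$, and the Virasoro relations with $C=c$ and $\Lambda=0$.

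This holds for every limit point of $\omega^s$ as $s\to\infty$. The set of limit points is invariant under dilations, and each of them is translation invariant and tempered. So the relations hold for all Schwartz functions.

These relations and Proposition \ref{twopoint} determine $\omega^\infty$. Indeed, let $\Omega$ be its GNS vector. By the form of the two-point function, $T(f)\Omega$ is a limit of vectors $T(g)\Omega$ with $T(g)^*\Omega=0$. For these, $\omega^\infty(AT(g))=\omega^\infty([A,T(g)])$, and the relations lower the degree. The same applies to $\bar T$. By induction there is only one limit point, and it is the vacuum functional.
\qed

\section{The critical $\phi^4_2$ model}\label{s7}

In this section $P=\lambda\phi^4+\sigma\phi^2+{\rm const}$, with $\lambda>0$ fixed and $\varepsilon=0$. Let $g_L$ be the spectral gap of $H_L$. We set
\[
\mathcal G=\{\sigma\in\R\mid\liminf_{L\to\infty}g_L>0\},\qquad\sigma_c=\sup(\R\setminus\mathcal G).
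\]

\subsection{A criterion for the gap}

The following lemma holds for any admissible polynomial. We claim no originality for its doubling argument. To our recollection, an argument of this kind underlies the recent work on the gap of the spin-one Heisenberg chain (cf.\ \cite{O2}). Let
\[
x(L,\beta)=\Tr e^{-\beta(H_L-E_L)}-1,\qquad d(L)=4\log Z(L,L)-\log Z(2L,2L).
\]
Neither quantity changes if a constant is added to $P$.

\begin{lemma}\label{gap}
{\rm (i)} If $d\le1/200$ on $[L_0,2L_0]$, then $g_L\ge(\log2)/(2L_0)$ for all $L\ge L_0$.

{\rm (ii)} If $\liminf g_L>0$, then $x(L,L)\to0$ and $d(L)\to0$.
\end{lemma}

\proof
Let $q(L,\beta)=2\log Z(L,\beta)-\log Z(L,2\beta)$. With $x=x(L,\beta)$ we have $x(L,2\beta)\le\min(x,x^2)$. Hence $\log(1+x)\le q(L,\beta)\le2x$, and
\[
q(L,2\beta)\le8q(L,\beta)^2\qquad\hbox{if }q(L,\beta)\le1 .
\]
By Nelson symmetry $2q(L,\beta)+q(2\beta,L)$ is symmetric in $L$ and $\beta$. For $\beta=L$ it equals $d(L)$.

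Suppose that $d=d(L)\le1/8$. Then $q(2L,2L)\le8d^2$ and
\[
q(4L,L)\le2q(2L,L)+q(2L,2L)\le3d .
\]
So $d(2L)=2q(2L,2L)+q(4L,2L)\le88d^2$. Under the hypothesis of (i) it follows that $d(2^nL)\le2^{-2^n}/100$ for $L\in[L_0,2L_0]$. Since $e^{-Lg_L}\le x(L,L)\le d(L)$ when $d(L)\le1$, this proves (i).

By (\ref{norm}) we have $Z(L,2\beta)\le e^{\pi\beta/6L}Z(L,\beta)$. Together with Nelson symmetry, this shows that $Z(L,L/2)$ and $Z(2L,L/2)$ grow at most polynomially in $L$. Now $x(R,L)\le e^{-Lg_R/2}Z(R,L/2)$ and $d(L)\le4x(L,L)+2x(2L,L)$. This proves (ii).
\qed

\subsection{Positivity of the central charge}

\begin{theorem}\label{critical}
The number $\sigma_c$ is finite. At $\sigma=\sigma_c$ the integer $m$ of Theorem \ref{main} is at least $3$, so that $1/2\le c<1$.
\end{theorem}

\proof
By (\ref{flow}), the model with large $\sigma$ is a rescaling of the model $\frac12\phi^2+\lambda'\phi^4$, where $\lambda'\to0$ as $\sigma\to\infty$. The partition functions of the latter converge to those of the free field, locally uniformly. So Lemma \ref{gap} shows that $\mathcal G$ contains all large $\sigma$.

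If $\sigma\in\mathcal G$, then by Lemma \ref{gap} the models $P+\mu\phi$ have a gap $g>0$, uniformly for small $\mu$ and large $L$. The canonical commutation relations give $|\partial_\mu^2E_L|\le L/g^2$. So the energy density $\varepsilon$ is differentiable at $\mu=0$. This is false for very negative $\sigma$, by the existence of the phase transition \cite{GJS} and the independence of $\varepsilon$ of the boundary conditions \cite{GRS}. Hence $\sigma_c$ is finite.

Let $U$ implement $\phi\mapsto-\phi$, and let $Z^-(L,\beta)=\Tr Ue^{-\beta H_L}$. The proof of Proposition \ref{nelson}, with $\vartheta=0$ and a Gaussian measure which is antiperiodic in time, gives $Z^-(L,\beta)=\Tr e^{-LH_\beta^-}$. Here $H^-_\beta$ is the Hamiltonian of the antiperiodic field on $S_\beta$. Since $Z^-\le Z$, we have $H_\beta^-\ge E_\beta$. Moreover
\begin{equation}\label{cover}
Z^-(L,\beta)\,Z(L,\beta)\le Z(L,2\beta).
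\end{equation}
Indeed, the ratios $Z^-(L,\beta)/Z(L,\beta)$ and $Z(L,2\beta)/Z(L,\beta)^2$ are limits of the same ratios for Ising ferromagnets, by the lattice approximation \cite{GRS} and the approximation of Simon and Griffiths \cite{SG}. For these (\ref{cover}) is Lemma \ref{ising}.

Let $\kappa=e^{-LE_L}\ge1$ and $x=x(L,L)$. The ground state is even, so $Z^-(2L,L)+Z(2L,L)\ge2$. By the above
\[
Z^-(2L,L)\le\kappa Z^-(L,L)\le\frac{Z(L,2L)}{1+x},\qquad Z(2L,L)=Z(L,2L)\le\kappa^2(1+x^2).
\]
Combining these bounds with Theorem \ref{mono}, we obtain
\begin{equation}\label{barrier}
e^{\pi c(L)/3}\ge\kappa^2\ge\frac{2(1+x)}{(1+x^2)(2+x)} .
\end{equation}
The right-hand side is larger than $1$ for $0<x\le1/3$.

Assume now that $c=0$ at $\sigma_c$, and let $0<\eta\le1/3$. The function $c(L)$ is continuous in $\sigma$ and non-increasing in $L$. So there are $L_0$ and a neighborhood of $\sigma_c$ in which (\ref{barrier}) excludes the value $x(L,L)=\eta$ for all $L\ge L_0$. For $\sigma>\sigma_c$ we know that $x(L,L)\to0$. By continuity in $L$ it follows that $x(L,L)<\eta$ for all $L\ge L_0$. Letting $\sigma\downarrow\sigma_c$, we get $x(L,L)\le\eta$ at $\sigma_c$.

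Since $\eta$ is arbitrary and $c=0$, we have $Z(L,L)\to1$ at $\sigma_c$, and hence $d(L)\to0$. By Lemma \ref{gap} (i) a neighborhood of $\sigma_c$ lies in $\mathcal G$. This contradicts the definition of $\sigma_c$.
\qed

\begin{remark}
By Theorems \ref{mono}, \ref{main} and \ref{critical}, the expected value $c=1/2$ at $\sigma_c$ is equivalent to the inequality $c(L)<7/10$ for one finite $L$. We have not verified this inequality.
\end{remark}

\appendix
\section{Reflection positive lowest weight states}\label{sA}

Let $L(\gamma,\Delta)$ be the irreducible Virasoro module with central charge $\gamma$ and lowest weight $\Delta$. Let $v$ be its normalized lowest weight vector and $\omega_{\gamma,\Delta}=(v,\cdot\,v)$. This functional is called {\em unitary} if $\omega_{\gamma,\Delta}(A^*A)\ge0$ for all $A$.

Define $T(y)$ as in Section \ref{s6}, and let $\theta$ be the anti-linear automorphism with $\theta(T(y))=T(-y)$. A functional $\omega$ is called {\em reflection positive} if $\omega(Y\theta(Y))\ge0$ for all polynomials $Y$ in the $T(f)$ with $f\in C_0^\infty(]0,\pi[)$.

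The following proposition is a euclidean counterpart of the results of Camassa, Longo, Tanimoto and Weiner \cite{CLTW} on KMS states of Virasoro nets. We give a direct proof, because we do not know in advance that our functionals define locally normal thermal states.

\begin{proposition}\label{weight}
Let $\mu$ be a compactly supported probability measure on the set of unitary pairs $(\gamma,\Delta)$ with $0\le\gamma\le1$. If $\int\omega_{\gamma,\Delta}\,d\mu$ is reflection positive, then $\Delta=0$ on the support of $\mu$.
\end{proposition}

\proof
{\em Reduction to one pair.} Let $z=e^{-iy}$ and ${\sf T}(z)=\sum_nL_nz^{-n-2}$. At distinct points the correlation functions of ${\sf T}$ are rational and symmetric. Their poles lie at $0$, at $\infty$ and on the diagonals. By Lemma \ref{kernel}, reflection positivity extends to polynomials $Y$ in the ${\sf T}(z)$ at distinct points of the upper half plane, with $\theta({\sf T}(z))={\sf T}(\bar z)$. Let $\cH_\theta$ be the Hilbert space defined by the scalar product $\omega(\theta(Y)Y')$.

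Contour integrals of such products give all vertex operators ${\sf Y}(w,z)$ of the Virasoro vertex algebra, and also multiplication by $\gamma$. Moreover $z^2{\sf T}(z)\to\Delta$ inside correlation functions as $z=i\epsilon\to0$, and the vectors $z^2{\sf T}(z)Y$ remain bounded in $\cH_\theta$. Taking weak limits repeatedly, we may multiply $Y$ by any real polynomial $p(\gamma,\Delta)$. Thus
\[
\int p^2\,\omega_{\gamma,\Delta}(\theta(Y)Y)\,d\mu\ge0 .
\]
Consequently $\omega=\omega_{\gamma,\Delta}$ is reflection positive for each pair in the support. In particular
\begin{equation}\label{CS}
|\omega(Y)|^2\le\omega(\theta(Y)Y).
\end{equation}
For $Y={\sf T}(i)$ this reads $\gamma/32-\Delta/2\ge0$. So $0\le\Delta\le\gamma/16$, which settles the case $\gamma=0$.

\medskip\noindent
{\em The case $0<\gamma<1$.} By \cite{FQS,W,DLM}, $V=L(\gamma,0)$ is a rational, $C_2$-cofinite, self-dual vertex operator algebra. Its irreducible modules are the unitary modules $L(\gamma,\Delta')$. We use the following results of Huang \cite{Hu1,Hu2,Hu3} on intertwining operators $\cY_i$ between such modules.
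\begin{itemize}
\item[(a)] The products $(v,\cY_1(v,z_1)\cdots\cY_n(v,z_n)v)$ converge for $|z_1|>\dots>|z_n|>0$. They continue analytically along all paths of distinct non-zero points, and their linear span is invariant under permutations of the points.
\item[(b)] Let $\cY$ be the intertwining operator with values in $V$ such that $\cY(v,\zeta)v=\zeta^{-2\Delta}({\bf 1}+O(\zeta))$, and let
\[
X(z_1,z_2)=(z_1-z_2)^{2\Delta}\,{\sf Y}\bigl(\cY(v,z_1-z_2)v,z_2\bigr).
\]
The series $\omega(X(z_1,z_2))$ and $\omega(X(z_3,z_4)X(z_1,z_2))$ converge when the points of each pair are close. Up to the prefactors, they are linear combinations of the functions in (a) with $n=2$ and $n=4$.
\item[(c)] For $n=2$, the product with intermediate module $V$ occurs with a non-zero coefficient. This is the non-vanishing of the vacuum entry of the fusing matrix and of its inverse, on which rigidity is based.
\end{itemize}
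The coefficients of $\cY(v,\zeta)v$ are real combinations of Virasoro monomials, so $\theta(X(z_1,z_2))=X(\bar z_1,\bar z_2)$. We apply Lemma \ref{kernel} on the universal cover of the set of pairs of distinct points in the upper half plane. It shows that (\ref{CS}) holds for $Y=X(i,i\epsilon)$, $0<\epsilon<1$, continued along the imaginary axis.

Let $\epsilon\to0$. For $n=2$, a product with intermediate weight $\Delta'$ is $\epsilon^{\Delta'-2\Delta}$ times a function holomorphic at $\epsilon=0$. For $\Delta'=0$ this function does not vanish at $0$. By (c) we get
\[
|\omega(Y)|\ge{\rm const}\cdot\epsilon^{-2\Delta}
\]
with a positive constant.

For $n=4$, we use the products in which the two points of order $\epsilon$ stand to the right. If the middle module has weight $\Delta'$, such a product is $\epsilon^{\Delta'-3\Delta}$ times a function holomorphic at $\epsilon=0$. This is clear in the radially ordered region. It persists under continuation as long as the two inner points have smaller modulus than the two outer ones, because the Laurent coefficients in $\epsilon$ are analytic in the remaining variables. Since $\Delta'\ge0$, we get $\omega(\theta(Y)Y)=O(\epsilon^{-3\Delta})$. Now (\ref{CS}) gives $4\Delta\le3\Delta$, so $\Delta=0$.

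\medskip\noindent
{\em The case $\gamma=1$.} Let $\alpha(z)=\sum_n\alpha_nz^{-n-1}$ be the free current, with $[\alpha_n,\alpha_m]=n\delta_{n+m,0}$, and let ${\sf T}=\frac12\wick{\alpha^2}$. Then $\omega$ is the restriction of the Fock state with $\alpha_0=q$, where $q^2=2\Delta\le1/8$. Set
\[
X(z_1,z_2)=z_1z_2\Bigl(\alpha(z_1)\alpha(z_2)+\frac{2}{(z_1-z_2)^2}\wick{\cosh\Bigl(\sqrt2\int_{z_2}^{z_1}\alpha\Bigr)}\Bigr).
\]
The bracket is the invariant quadratic expression in the three $SU(2)$ currents at level one. The $SU(2)$-invariant part of that vertex algebra is $L(1,0)$ \cite{DG}. So the Laurent coefficients of $X$ in $z_1-z_2$ are Virasoro vertex operators, with real coefficients. By Lemma \ref{kernel}, $X_\epsilon=X(i,i\epsilon)$ defines a vector in $\cH_\theta$.

Its correlation functions are given by Wick's theorem. With the other insertions fixed, the two exponentials contribute $O(\epsilon^{1-\sqrt2|q|})$. Hence $X_\epsilon\to q\,i\alpha(i)$ inside correlation functions. In $\omega(\theta(X_\epsilon)X_\epsilon)$, two exponentials with signs $s,s'$ contribute $O(\epsilon^{2+2ss'-\sqrt2q(s+s')})$, which is bounded. The other terms are bounded as well. So the vectors $X_\epsilon-\omega(X_\epsilon)$ have a weak limit in $\cH_\theta$. Its squared norm is the iterated limit of their scalar products, namely
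\[
q^2\,\frac{\bar zz}{(\bar z-z)^2}\Big|_{z=i}=-\frac{q^2}4 .
\]
Therefore $q=0$.
\qed

\section{Miscellaneous results}\label{sB}

The first lemma is well known (see \cite{G}).

\begin{lemma}\label{kernel}
Let $\mathcal X$ be a disjoint union of connected complex manifolds. Let $k(x,y)$ be a kernel on $\mathcal X$, anti-holomorphic in $x$ and holomorphic in $y$. Assume that $k$ is positive definite on a set which contains, in some chart of each component, a non-empty open set of real points. Then $k$ is positive definite on $\mathcal X$.
\end{lemma}

\proof
On the given set write $k(x,y)=(\xi(x),\xi(y))$. The function $\xi$ is smooth at the real points, and the squared norms of its Taylor coefficients are Taylor coefficients of $k$. By Cauchy's estimates the Taylor series of $\xi$ converges in every coordinate polydisc around such a point. The scalar products of the resulting vectors are given by $k$. Any finite set of points is reached by finitely many steps of this kind.
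\qed

The second lemma is a case of the automatic Lorentz covariance of local two-point functions \cite{BEG}. The proof uses Dyson's auxiliary variable \cite{Dy}.

\begin{lemma}\label{KL}
Let $\nu_k$, $k\in\R$, be a measurable family of measures on $[|k|,\infty[$ with mass at most $k^4$. Assume that $\int e^{ikx}\cos(Et)\,\nu_k(dE)\,dk$ vanishes for $|x|>|t|$. Then the image of $k^{-4}\nu_k$ under $E\mapsto\sqrt{E^2-k^2}$ is the same measure for almost all $k$.
\end{lemma}

\proof
The distribution
\[
w(t,x,y)=\int e^{ikx}\cos(Et)\cos\bigl(y\sqrt{E^2-k^2}\bigr)\,\nu_k(dE)\,dk
\]
solves the wave equation in $2+1$ dimensions. Its Cauchy data on the non-characteristic plane $y=0$ vanish for $|x|>|t|$. By Holmgren's theorem \cite[Section 8.6]{Ho}, $w$ vanishes near each segment $\{x=x_0,\ y=0,\ |t|<|x_0|\}$, and then in the double cone spanned by this segment. These double cones cover the set $\{t=0,\ x\ne0\}$.

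So for every $y$ the distribution $w(0,\cdot,y)$ is supported at the origin. Hence $\int\cos(y\sqrt{E^2-k^2})\,\nu_k(dE)$ is almost everywhere a polynomial in $k$. Being bounded by $k^4$, it is a multiple of $k^4$. A finite measure on $[0,\infty[$ is determined by its cosine transform at rational $y$, and the lemma follows.
\qed

The last lemma is a variant of the switching argument of Griffiths, Hurst and Sherman \cite{GHS}.

\begin{lemma}\label{ising}
Let $Z$ be the partition function of an Ising ferromagnet in zero field on a finite graph, and let $S$ be a set of edges. Let $Z^-$ be obtained by reversing the signs of the couplings on $S$. Let $\tilde Z$ be the partition function of the double cover in which the edges of $S$ change sheets. Then $ZZ^-\le\tilde Z$.
\end{lemma}

\proof
We expand the Boltzmann factors in powers of the couplings and sum over the spins. Both sides become sums over multigraphs $\mathfrak m$ on the base graph with even degrees, with the same non-negative weights. Let $\mathcal Z$ be the group of even subgraphs of $\mathfrak m$.

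In $ZZ^-$ the weight of $\mathfrak m$ is multiplied by $\sum_{\mathfrak n\in\mathcal Z}(-1)^{|\mathfrak n\cap S|}$. This sum equals $|\mathcal Z|$ if every cycle of $\mathfrak m$ meets $S$ an even number of times, and it vanishes otherwise.

In $\tilde Z$ the weight is multiplied by the number of ways to lift the edges of $\mathfrak m$ so that all degrees are even. These lifts solve an affine system over $\Z/2\Z$ whose homogeneous part defines $\mathcal Z$. So their number is $|\mathcal Z|$ or $0$. If every cycle meets $S$ evenly, then the cover is trivial over $\mathfrak m$, and a lift exists.
\qed

\end{document}
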